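\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Prim}{\mathcal{P}}
\newcommand{\Mil}{\mathcal{M}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\hDelta}{\widehat{\Delta}}
\newcommand{\hdelta}{\widehat{\delta}}
\newcommand{\hnabla}{\widehat{\nabla}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Stable Einstein metrics on the five-sphere]{Kohn--Rossi cohomology and stable Einstein metrics on the five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

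\begin{abstract}
We determine the nonpositive spectrum of the Einstein operator on every compact simply connected Sasaki--Einstein five-manifold. It is carried entirely by the Kohn--Rossi cohomology of bidegree $(1,1)$, and each eigenvalue is a quadratic polynomial in the charge of the Reeb flow. Linear stability thus becomes an algebraic property of the Calabi--Yau cone. As the main application, we show that the sphere $\mathbb{S}^5$ carries Einstein metrics which are not round but are stable, are local maxima of the Yamabe functional and of Perelman's entropy, and attract the Ricci flow. We exhibit seven strictly stable ones and a stable family with ten parameters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sasakian manifolds go back to \cite{Sasaki} and are the links of K\"ahler cones. Those which are Einstein have attracted attention from two sides since the late 1990s. In dimension five they serve as internal spaces in the AdS/CFT correspondence \cite{Maldacena}, where the spectra of their natural Laplacians give the dimensions of operators of a conformal field theory. They are also a rich source of Einstein metrics with positive scalar curvature: Boyer, Galicki and Koll\'ar \cite{BGK} constructed dozens of families on $\mathbb{S}^5$ alone. These metrics are not explicit, which makes their spectra hard to reach. The spectral question that matters most for an Einstein metric is whether it is stable, and this is the question we answer here in dimension five.

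Let $(M^{5},g,\xi)$ be a compact Sasakian manifold. Thus $\xi$ is a Killing field of length one, and with $\eta=\xi^\flat$ and $\phi=\nabla\xi$ one has
\[
\phi^2=-I+\eta\otimes\xi,\qquad (\nabla_Y\phi)Z=\eta(Z)Y-g(Y,Z)\xi .
\]
We assume that $g$ is Einstein. Then $\Ric=4g$, and the cone $X=(0,\infty)\times M$ with the metric $dr^2+r^2g$ is K\"ahler and Ricci-flat. A symmetric $2$-tensor on $M$ is called a \emph{TT-tensor} if its trace and its divergence vanish. The \emph{Einstein operator}
\[
\Delta_E=\nabla^*\nabla-2\mathring{R}
\]
preserves TT-tensors, and on them it governs the second variation of the total scalar curvature. We always restrict it to this space. The metric is \emph{stable} if $\Delta_E\geq 0$ and \emph{strictly stable} if $\Delta_E>0$. Its \emph{coindex} is the number of negative eigenvalues of $\Delta_E$, and its \emph{nullity} is $\dim\ker\Delta_E$.

\begin{remark}
Our Sasakian conventions are those of \cite{HRW}. The curvature action is normalized by $\mathring{R}g=\Ric$, so the Lichnerowicz Laplacian of $M$ is $\Delta_E+8$. Some authors say semistable and stable where we say stable and strictly stable.
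\end{remark}

Stable Einstein metrics of positive scalar curvature are the candidates for attractors of the Ricci flow \cite{CHI,CaoHe,Kr2}, and few are known. Earlier work falls into three groups.
\begin{enumerate}
\item[(I)] Many compact symmetric spaces are stable, by work going back to Koiso \cite{Koiso1}. Non-symmetric examples were found much later, among homogeneous spaces \cite{SSW,Schwahn}.
\item[(II)] On spheres, the homogeneous Einstein metrics other than the round one are unstable, and Gibbons, Hartnoll and Pope \cite{GHP} found negative modes for metrics of B\"ohm.
\item[(III)] On Sasaki--Einstein five-manifolds one has $\Delta_E\geq-4$ \cite{GHP}. Wang and Wang \cite{WW} proved instability for several families of manifolds with real Killing spinors. Semmelmann, Wang and Wang \cite{SWW} proved it for every Sasaki--Einstein manifold with $b_2>0$.
\end{enumerate}
These results do not cover Sasaki--Einstein metrics on spheres. We know of no earlier example of a stable Einstein metric on a sphere other than the round one, nor of a stable Sasaki--Einstein metric of nonconstant curvature.

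In this paper we show that such metrics exist on $\mathbb{S}^5$. Our starting point is the work of Habib, Richardson and Wolak \cite{HRW}, who decompose the Kohn--Rossi cohomology according to the \emph{charge} $q$, defined by $\Lie_\xi\beta=iq\beta$, and relate the pieces to eigenvalues of the Hodge Laplacian. We prove that in dimension five these pieces account for \emph{all} nonpositive eigenvalues of $\Delta_E$.

In Section~\ref{sec:forms} we study the Kohn--Rossi groups $H^{1,1}(q)$ of bidegree $(1,1)$ and charge $q$. Put
\[
b(q)=\dim H^{1,1}(q)\quad\text{for }q\neq 0,\qquad b(0)=b_2(M).
\]
These numbers are finite and satisfy $b(q)=b(-q)$. Section~\ref{sec:cone} describes the homogeneous harmonic forms of small growth on the cone. From this description we derive the following formula in Section~\ref{sec:spectrum}.

\begin{theorem}\label{thm:spectrum}
Let $(M^5,g,\xi)$ be a compact simply connected Sasaki--Einstein manifold. For every $\mu\leq0$, the multiplicity of $\mu$ as an eigenvalue of $\Delta_E$ is
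\[
\sum_{q^2-4=\mu}b(q)\;+\;2\sum_{(q+1)(q-3)=\mu}b(q).
\]
In particular, the coindex of $g$ is
\[
\sum_{-2<q<2}b(q)+2\sum_{-1<q<3}b(q),
\]
and its nullity is $2b(1)+2b(2)+2b(3)$.
\end{theorem}

Parts of this picture were known or expected. The eigentensors with $q=0$ in the first sum are those of \cite{SWW}, and the ones with $q=3$ in the second sum are the Sasakian deformations studied by van Coevering \cite{vC}. In the physics literature, the Kaluza--Klein spectrum of the homogeneous space $T^{1,1}$ was computed in \cite{CDDF}. Eager, Schmude and Tachikawa \cite{EST} arranged the modes of a general Sasaki--Einstein five-manifold into superconformal multiplets built from eigenfunctions and Kohn--Rossi classes; see also \cite{Tasker}. The two polynomials above are the ones that this multiplet structure suggests. For stability the essential point is that there are no other nonpositive eigenvalues, although neither the metric nor its scalar spectrum is known.

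Section~\ref{sec:deformations} expresses $b(q)$ through the space $H^1(X,TX)$ of first order deformations of the complex manifold $X$. A subscript $w$ will denote the part on which $\Lie_\xi$ acts by $iw$.

\begin{theorem}\label{thm:criterion}
Let $(M^5,g,\xi)$ be a compact simply connected Sasaki--Einstein manifold. Then $b(q)=\dim H^1(X,TX)_{q-3}$ for all $q>0$. Consequently, $g$ is stable if and only if
\[
b_2(M)=0\quad\text{and}\quad H^1(X,TX)_w=0\ \text{ for }-3<w<0,
\]
and it is strictly stable if and only if, in addition, $H^1(X,TX)_0=0$.
\end{theorem}

For instance, every simply connected toric Sasaki--Einstein five-manifold has coindex $3b_2$ and nullity zero (Corollary~\ref{cor:toric}).

In Section~\ref{sec:stability} we pass from the linear to the nonlinear theory. An Einstein metric $g$ is \emph{dynamically stable} if every volume-normalized Ricci flow that starts close enough to $g$ exists for all time and, modulo diffeomorphisms, stays close to $g$ and converges to an Einstein metric. Let $f$ be a polynomial on $\mathbb{C}^4$ with an isolated critical point at the origin, weighted homogeneous of degree $d$ for positive integer weights $w_0,\dots,w_3$. We write
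\[
I=w_0+\dots+w_3-d,\qquad \Mil=\mathbb{C}[z_0,\dots,z_3]/(\partial_0f,\dots,\partial_3f)=\bigoplus_k\Mil_k
\]
for its index and its graded Milnor algebra. We call $M$ a \emph{Sasaki--Einstein link of $f$} if its cone is biholomorphic to $\{f=0\}\setminus\{0\}$, with $\xi$ a positive multiple of the generator of the weighted circle action. Such a link is simply connected.

\begin{theorem}\label{thm:links}
Let $(M^5,g,\xi)$ be a Sasaki--Einstein link of $f$. Assume that $I=1$ and that $w_i+w_j<d$ for all $i\neq j$. Then:
\begin{itemize}
\item The coindex of $g$ is $3b_2(M)$.
\item Near $g$, the premoduli space of Einstein metrics is a manifold of dimension $2\dim\Mil_d$. Up to scaling and diffeomorphisms, every Einstein metric near $g$ is a Sasaki--Einstein link of a polynomial with the same weights and degree.
\item If $b_2(M)=0$, then $g$ is stable and dynamically stable, and it is a local maximum of Perelman's shrinker entropy and of the Yamabe functional.
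\end{itemize}
\end{theorem}

Section~\ref{sec:examples} applies this to metrics of Boyer, Galicki and Koll\'ar and gives our main result.

\begin{theorem}\label{thm:sphere}
The standard smooth sphere $\mathbb{S}^5$ carries the following Einstein metrics with $\Ric=4g$, none of which is round:
\begin{itemize}
\item seven strictly stable metrics with pairwise different volumes;
\item a family of stable metrics which is an open subset of the premoduli space of Einstein metrics and has dimension ten.
\end{itemize}
Each of these metrics is a local maximum of Perelman's shrinker entropy and of the Yamabe functional, and is dynamically stable. For each of the first seven, there is an open set of metrics on $\mathbb{S}^5$ whose normalized Ricci flow converges to it up to scaling and diffeomorphisms.
\end{theorem}

The round metric is therefore not the only attractor of the Ricci flow on $\mathbb{S}^5$. The same section contains Einstein metrics on $\mathbb{S}^5$ of arbitrarily large coindex. Our method is specific to dimension five, and we do not settle the corresponding question on higher spheres. An appendix collects the routine computations over the cone.

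\section{Differentials and primitive harmonic forms}\label{sec:forms}

From now on, $(M^5,g,\xi)$ is a compact, connected and simply connected Sasaki--Einstein manifold. A form is \emph{horizontal} if its interior product with $\xi$ vanishes. We denote by $\Omega^{j,k}$ the space of complex horizontal forms of type $(j,k)$, and by $\Omega^{j,k}(q)$ the subspace of forms of charge $q$. Let $\partial$ and $\dbar$ be the Kohn--Rossi differentials and let $L=\frac12d\eta\wedge$. We use the following facts from \cite[Sections 2--5]{HRW}; see also \cite{Tanaka}. On horizontal forms,
\begin{equation}\label{eq:d}
d=\partial+\dbar+\eta\wedge\Lie_\xi,\qquad \partial\dbar+\dbar\partial=-2L\Lie_\xi .
\end{equation}
The Laplacians of $\partial$ and $\dbar$ satisfy
\begin{equation}\label{eq:laplacians}
\Delta_\partial=\Delta_{\dbar}+2q(2-j-k)\qquad\text{on }\Omega^{j,k}(q).
\end{equation}
The $\dbar$-cohomology $H^{j,k}(q)$ of $\Omega^{j,\bullet}(q)$ is finite dimensional and isomorphic to the kernel of $\Delta_{\dbar}$ on $\Omega^{j,k}(q)$. Since $\Delta_\partial\geq0$, Equation \eqref{eq:laplacians} gives
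\begin{equation}\label{eq:vanishing}
H^{2,1}(q)=H^{2,2}(q)=0\quad\text{for }q>0,
\end{equation}
and it shows that a nonzero CR function of charge $q$ has $q\geq0$.

\begin{definition}
A form $\beta\in\Omega^{1,1}$ is primitive if $L\beta=0$. We let $\Prim$ be the space of primitive forms in $\Omega^{1,1}$ with $\partial\beta=\dbar\beta=0$, and we put $\Prim(q)=\Prim\cap\Omega^{1,1}(q)$.
\end{definition}

Complex conjugation maps $\Prim(q)$ onto $\Prim(-q)$. The next lemma is where the dimension of $M$ matters most.

\begin{lemma}\label{lem:primitive}
\mbox{}
\begin{enumerate}
\item A primitive form $\beta\in\Omega^{1,1}$ is co-closed if and only if $\beta\in\Prim$.
\item On $\Prim$, the Hodge Laplacian is $\Delta=-\Lie_\xi^2$.
\item For $q\neq0$, the space $\Prim(q)$ is the kernel of $\Delta_{\dbar}$ on $\Omega^{1,1}(q)$. Hence $\dim\Prim(q)=b(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
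The contact distribution has rank four, and primitive $(1,1)$-forms are anti-self-dual on it. Thus $*\beta=-\eta\wedge\beta$. As $d\eta\wedge\beta=0$, we get $d{*\beta}=\eta\wedge(\partial\beta+\dbar\beta)$, which proves (1). If $\beta\in\Prim$, then $d\beta=\eta\wedge\Lie_\xi\beta$, so $*d\beta=-\Lie_\xi\beta$. Therefore $\Delta\beta=\delta d\beta=-{*d}{*d}\beta=-\Lie_\xi^2\beta$, which is (2).

For $\beta\in\Prim(q)$, the form $\dbar^*\beta$ is the $(1,0)$-component of $\delta\beta=0$, so $\Delta_{\dbar}\beta=0$. Conversely, suppose that $\beta\in\Omega^{1,1}(q)$ and $\Delta_{\dbar}\beta=0$. Then $\Delta_\partial\beta=0$ by \eqref{eq:laplacians}, hence $\partial\beta=\dbar\beta=0$. Now \eqref{eq:d} gives $qL\beta=0$, and (3) follows.
\end{proof}

\section{Laplacians on the cone}\label{sec:cone}

We identify $M$ with $\{r=1\}\subset X$ and tensors on $M$ with their pullbacks to $X$. Operators on $X$ carry a hat. Let $J$ be the complex structure of $X$, and put
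\[
e=r\partial_r,\qquad E=\tfrac12(e-i\xi),\qquad \theta=\frac{dr}{r}+i\eta .
\]
Then $\hnabla e=\mathrm{Id}$ and $Je=\xi$, the vector field $E$ is holomorphic, and $\theta$ has type $(1,0)$. The K\"ahler form is $r\,dr\wedge\eta+\frac12r^2d\eta$. Since $X$ is simply connected and Ricci-flat, it carries a nonzero parallel $(3,0)$-form $\Upsilon$. It satisfies $\Lie_e\Upsilon=3\Upsilon$ and $\Lie_{\overline E}\Upsilon=0$, so it has charge $3$.

We write $\hDelta$ for the Lichnerowicz Laplacian on tensors of $X$, and we call a tensor \emph{harmonic} if it lies in the kernel of $\hDelta$. On forms this operator is the Hodge Laplacian. It equals $\hnabla^*\hnabla$ on functions and $1$-forms, and $\hnabla^*\hnabla-2\mathring{R}$ on symmetric $2$-tensors. It commutes with all parallel bundle maps \cite{SW} and, because $X$ is Ricci-flat, with the divergence $\hdelta\tau=-\sum_i(\hnabla_{e_i}\tau)(e_i,\cdot)$ of $2$-tensors.

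A complex tensor $\tau$ on $X$ has \emph{rate} $\nu\in\mathbb{C}$ if $\hnabla_e\tau=\nu\tau$. For a covariant $p$-tensor $\beta$ on $M$, the tensor $r^k\beta$ has rate $k-p$. Covariant differentiation lowers the rate by one, and contraction with $e$ raises it by one. The following standard formulas are proved in Section~\ref{sec:appendix}.

\begin{lemma}\label{lem:formulas}
\mbox{}
\begin{enumerate}
\item If $\tau$ has rate $\nu$, then $\hDelta(r^k\tau)=r^k\hDelta\tau-k(k+2\nu+4)r^{k-2}\tau$.
\item A harmonic function or $1$-form of rate $\nu$ with $-4<\Re\nu<0$ vanishes.
\item If $\tau$ is a symmetric or skew $2$-tensor, then $\hDelta(e\lrcorner\tau)=e\lrcorner\hDelta\tau+2\hdelta\tau$.
\item For a $p$-form $\beta$ on $M$ we have $\hdelta(r^k\beta)=r^{k-2}\delta\beta$. If $\delta\beta=0$, then
\[
\hDelta(r^k\beta)=r^{k-2}\big(\Delta\beta-k(k+4-2p)\beta\big).
\]
\item For a trace-free symmetric $2$-tensor $h$ on $M$ we have $\hdelta(r^kh)=r^{k-2}\delta h$. If $\delta h=0$, then
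\[
\hDelta(r^{\nu+2}h)=r^{\nu}\big(\Delta_Eh-\nu(\nu+4)h\big).
\]
\end{enumerate}
\end{lemma}

We next describe the harmonic forms that will occur. Arguments of this kind are familiar from the analysis of conical Calabi--Yau metrics; compare \cite{ConlonHein,HeinSun,FHN}.

\begin{lemma}\label{lem:radial}
Let $\psi$ be a harmonic co-closed $2$-form of rate $s$ on $X$. If $-6<\Re s<0$, then $e\lrcorner\psi=0$. If $s=0$, then $e\lrcorner\psi$ is dual to a Killing field of $X$.
\end{lemma}

\begin{proof}
The $1$-form $\alpha=e\lrcorner\psi$ is harmonic by Lemma~\ref{lem:formulas}(3). It also satisfies $\hdelta\alpha=-e\lrcorner\hdelta\psi=0$ and $\alpha(e)=0$. Thus $\alpha=r^{s+2}\alpha_0$ for a $1$-form $\alpha_0$ on $M$, and Lemma~\ref{lem:formulas}(4) gives
\[
\delta\alpha_0=0,\qquad \Delta\alpha_0=(s+2)(s+4)\alpha_0 .
\]
Since $\Ric=4g$, the Bochner formula for co-closed $1$-forms reads
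\[
\int_M\langle\Delta\alpha_0,\alpha_0\rangle=8\int_M|\alpha_0|^2+\frac12\int_M|\Lie_{\alpha_0^\sharp}g|^2 .
\]
If $-6<\Re s<0$, the real part of $(s+2)(s+4)$ is less than $8$, so $\alpha_0=0$. If $s=0$, then $\alpha_0^\sharp$ is a Killing field of $M$. Its $r$-independent extension is a Killing field of $X$, dual to $r^2\alpha_0$.
\end{proof}

\begin{lemma}\label{lem:oneone}
Let $\psi$ be a primitive $(1,1)$-form of rate $s$ on $X$ with $e\lrcorner\psi=0$. Then $\psi$ is harmonic if and only if $\psi=r^{s+2}\beta$ with
\[
\beta\in\bigoplus_{q^2=(s+2)^2}\Prim(q).
\]
Moreover, $\dim\Prim(0)=b_2(M)=b(0)$.
\end{lemma}

\begin{proof}
Since $\psi$ is $J$-invariant, we also have $\xi\lrcorner\psi=0$. Hence $\psi=r^{s+2}\beta$ with $\beta\in\Omega^{1,1}$ primitive. If $\psi$ is harmonic, it is co-closed by Lemma~\ref{lem:formulas}(3). Then $\beta$ is co-closed, and $\beta\in\Prim$ by Lemma~\ref{lem:primitive}(1). For any $\beta\in\Prim$, Lemmas~\ref{lem:formulas}(4) and~\ref{lem:primitive}(2) give
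\[
\hDelta(r^{s+2}\beta)=-r^s\big(\Lie_\xi^2+(s+2)^2\big)\beta .
\]
As $\Lie_\xi$ is skew-adjoint and preserves $\Prim$, this proves the first claim.

The elements of $\Prim(0)$ are harmonic on $M$. Conversely, a harmonic $2$-form $\beta$ on $M$ is harmonic of rate $-2$ on $X$. Its component along the K\"ahler form is a harmonic function of rate $-2$. Its $(2,0)$- and $(0,2)$-components are identified, by means of $\Upsilon$, with harmonic $1$-forms of rate $-2$. All of these vanish by Lemma~\ref{lem:formulas}(2). Thus $\beta$ is a primitive $(1,1)$-form on $X$, and $\beta\in\Prim(0)$ by the first claim.
\end{proof}

\begin{lemma}\label{lem:twoone}
Let $\beta\in\Omega^{1,1}$ be primitive, and let $-5<\Re\nu<1$. The form $\gamma=r^{\nu+3}\theta\wedge\beta$ is harmonic if and only if
\[
\beta\in\bigoplus_{(q+1)(q-3)=\nu(\nu+4)}\Prim(q).
\]
\end{lemma}

\begin{proof}
Using $d\theta=i\,d\eta$ and $d\eta\wedge\beta=0$, we compute
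\begin{equation}\label{eq:dgamma}
d(r^k\theta\wedge\beta)=r^k\Big(\frac{dr}{r}\wedge\eta\wedge(ik\beta-\Lie_\xi\beta)-\theta\wedge(\partial\beta+\dbar\beta)\Big).
\end{equation}
Suppose that $\gamma$ is harmonic. Then the Hodge dual of $d\gamma$ on $X$ is a harmonic co-closed $2$-form of rate $\nu-1$. By Lemma~\ref{lem:radial} its interior product with $e$ vanishes, which means that $dr\wedge d\gamma=0$. By \eqref{eq:dgamma} this says that $\partial\beta+\dbar\beta=0$, so $\beta\in\Prim$.

For fixed $\nu$, the forms $\beta$ for which $\gamma$ is harmonic lie in an eigenspace of an elliptic operator on $M$. They form a finite dimensional space invariant under the Reeb flow, and this space is spanned by elements of definite charge. It is therefore enough to compute $\hDelta\gamma$ for $\beta\in\Prim(q)$.

In that case $\gamma_0=r^q\theta\wedge\beta$ is closed by \eqref{eq:dgamma}. It is a primitive $(2,1)$-form on a threefold, so it is a constant multiple of its Hodge dual and is co-closed as well. Thus $\gamma_0$ is harmonic of rate $q-3$. Lemma~\ref{lem:formulas}(1) with $k=\nu+3-q$ gives
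\[
\hDelta\gamma=r^{-2}\big((q+1)(q-3)-\nu(\nu+4)\big)\gamma ,
\]
and the lemma follows.
\end{proof}

\section{Spectrum of the Einstein operator}\label{sec:spectrum}

We are ready to prove Theorem~\ref{thm:spectrum}. The idea is to show first that an eigentensor with nonpositive eigenvalue is horizontal, and then to treat its components of pure type separately.

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
Fix $\mu\leq0$ and put $\nu=-2+\sqrt{\mu+4}$. Then $\nu(\nu+4)=\mu$, and either $\nu\in[-2,0]$ or $\Re\nu=-2$. Let $V$ be the space of complex symmetric $2$-tensors $\tau$ on $X$ which have rate $\nu$, are trace-free and harmonic, and satisfy $e\lrcorner\tau=0$. Such a tensor is divergence-free by Lemma~\ref{lem:formulas}(3). By Lemma~\ref{lem:formulas}(5), the map $h\mapsto r^{\nu+2}h$ is an isomorphism from the complexified $\mu$-eigenspace of $\Delta_E$ onto $V$. So we have to compute $\dim_{\mathbb{C}}V$.

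Let $\tau\in V$ and decompose it by type as $\tau=\tau^{2,0}+\tau^{1,1}+\tau^{0,2}$, where
\[
\tau^{1,1}(Y,Z)=\tfrac12\big(\tau(Y,Z)+\tau(JY,JZ)\big).
\]
Each component is trace-free and harmonic of rate $\nu$. So is the primitive $(1,1)$-form $\psi=\tau^{1,1}(J\cdot,\cdot)$. The divergences of $\tau^{1,1}$ and $\psi$ are harmonic $1$-forms of rate $\nu-1$, and $-3\leq\Re(\nu-1)\leq-1$. Hence Lemma~\ref{lem:formulas}(2) gives
\[
\hdelta\tau^{1,1}=0,\qquad \hdelta\psi=0 .
\]

\emph{Step 1: we have $\xi\lrcorner\tau=0$.} Since $e\lrcorner\tau=0$, the definition of $\psi$ gives $\xi\lrcorner\tau=2\,e\lrcorner\psi$. If $\nu\neq0$, this vanishes by Lemma~\ref{lem:radial}.

Suppose that $\nu=0$. We may assume that $\tau$ is real. By Lemma~\ref{lem:radial}, the form $\xi\lrcorner\tau$ is dual to a Killing field $K$ of rate one. The endomorphism $A=\hnabla K$ is skew, so the symmetric part of $\hnabla(JK)=JA$ is $\frac12(JA+AJ)$. This commutes with $J$, and therefore
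\begin{equation}\label{eq:pairing}
\langle\tau,\hnabla(JK)\rangle=\langle\tau^{1,1},\hnabla(JK)\rangle .
\end{equation}
Let $S$ be a divergence-free symmetric $2$-tensor of rate zero. The vector field dual to $S(JK,\cdot)$ has divergence $\langle S,\hnabla(JK)\rangle$, which is independent of $r$. The divergence theorem on $\{r\leq1\}$ then gives
\[
\int_M\langle S,\hnabla(JK)\rangle=6\int_MS(e,JK).
\]
We apply this to $S=\tau$ and to $S=\tau^{1,1}$, and use \eqref{eq:pairing}:
\[
0=\int_M\tau(e,JK)=\int_M\tau^{1,1}(e,JK)=-\frac12\int_M\tau(\xi,K)=-\frac12\int_M|K|^2 .
\]
Thus $K=0$, as claimed.

\emph{Step 2: the space $V$ splits by type.} By Step 1, we have $e\lrcorner\tau^{1,1}=0$, and hence $e\lrcorner\tau^{2,0}+e\lrcorner\tau^{0,2}=0$. These two $1$-forms have different types, so each of them vanishes. All three components of $\tau$ thus lie in $V$, and
\[
V=V^{2,0}\oplus V^{1,1}\oplus V^{0,2}.
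\]

\emph{Step 3: the dimensions of the summands.} The map $\tau\mapsto\psi$ identifies $V^{1,1}$ with the space of harmonic forms described in Lemma~\ref{lem:oneone} for $s=\nu$. Since $(\nu+2)^2=\mu+4$, we obtain
\[
\dim V^{1,1}=\sum_{q^2-4=\mu}b(q).
\]

To treat $V^{0,2}$, choose a local unitary frame $\varepsilon_0,\varepsilon_1,\varepsilon_2$ of $T^{1,0}X$ with $\varepsilon_0$ proportional to $E$. In the dual coframe $\varepsilon^0,\varepsilon^1,\varepsilon^2$, the form $\varepsilon^0$ is proportional to $\theta$. The formula
\[
\tau\longmapsto\gamma=\sum_{j,k}\tau(\overline{\varepsilon}_j,\overline{\varepsilon}_k)\;\overline{\varepsilon}^{\,k}\wedge(\varepsilon_j\lrcorner\Upsilon)
\]
defines a parallel isomorphism from symmetric tensors of type $(0,2)$ onto primitive $(2,1)$-forms. It therefore preserves rates and harmonicity. The condition $e\lrcorner\tau=0$ says that only the indices $j,k\in\{1,2\}$ occur. For a tensor of rate $\nu$, this is equivalent to $\gamma=r^{\nu+3}\theta\wedge\beta$ with $\beta\in\Omega^{1,1}$ primitive. Lemma~\ref{lem:twoone} now gives
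\[
\dim V^{0,2}=\sum_{(q+1)(q-3)=\mu}b(q).
\]
Conjugation identifies $V^{2,0}$ with the space $V^{0,2}$ for the rate $\overline\nu$. As $\overline\nu(\overline\nu+4)=\mu$, it has the same dimension. This proves the multiplicity formula.

The coindex is obtained by summing over $\mu<0$. For $\mu=0$ the contributing charges are $q=\pm2$ in the first sum and $q=-1,3$ in the second, and $b(-q)=b(q)$ gives the nullity.
\end{proof}

For the Ricci flow we also need the bottom of the scalar spectrum. The next statement is known (see \cite{ConlonHein,HeinSun}, and \cite{GMSY} for the eigenvalues of CR functions). We include the proof, which is immediate from Lemma~\ref{lem:radial}.

\begin{proposition}\label{prop:scalar}
The eigenvalues of $\Delta$ on functions which lie in $(0,12)$ are the numbers $q(q+4)$, where $q\in(0,2)$ is the charge of a nonzero CR function.
\end{proposition}

\begin{proof}
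A function $u$ of charge $q$ is CR if and only if $r^qu$ is holomorphic, and then $\Delta u=q(q+4)u$. Conversely, let $u$ be real and nonzero with $\Delta u=k(k+4)u$ and $0<k<2$. Then $F=r^ku$ is harmonic, and $\psi=dd^cF$ is a closed harmonic $2$-form of rate $k-2$. It is co-closed by Lemma~\ref{lem:formulas}(2), so $e\lrcorner\psi=0$ by Lemma~\ref{lem:radial}. Hence $k\psi=\Lie_e\psi=d(e\lrcorner\psi)=0$, and $F$ is pluriharmonic. It follows that $E(F)$ is holomorphic and homogeneous of degree $k$. It is nonzero because $2\Re E(F)=kF$, and it restricts to a CR function of charge $k$.
\end{proof}

\section{Relation to deformations of the cone}\label{sec:deformations}

The closure of the Reeb flow is a torus $\mathbb{T}$ acting holomorphically on $X$. For a $\mathbb{T}$-equivariant holomorphic vector bundle $\mathcal{E}$, we write $H^k(X,\mathcal{E})_w$ for the cohomology of the Dolbeault subcomplex on which $\Lie_\xi=iw$. By averaging over $\mathbb{T}$, this is the corresponding eigenspace in $H^k(X,\mathcal{E})$. From here on $TX$ and $T^*X$ denote the holomorphic bundles, and $N\subset T^*X$ is the annihilator of $E$. The following standard comparison is proved in Section~\ref{sec:appendix}.

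\begin{lemma}\label{lem:dolbeault}
The map $\beta\mapsto r^q\beta$ induces isomorphisms $H^{j,k}(q)\cong H^k(X,\Lambda^jN)_q$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Contraction with $E$ gives an exact sequence of equivariant holomorphic bundles
\[
0\longrightarrow\Lambda^2N\longrightarrow\Lambda^2T^*X\longrightarrow N\longrightarrow0 .
\]
By Lemma~\ref{lem:dolbeault}, its long exact sequence in charge $q$ contains
\[
H^{2,1}(q)\longrightarrow H^1(X,\Lambda^2T^*X)_q\longrightarrow H^{1,1}(q)\longrightarrow H^{2,2}(q).
\]
For $q>0$ the outer terms vanish by \eqref{eq:vanishing}. Contraction with $\Upsilon$ identifies $TX$ with $\Lambda^2T^*X$ and raises the charge by $3$. Hence $b(q)=\dim H^1(X,TX)_{q-3}$.

By Theorem~\ref{thm:spectrum} and the symmetry of $b$, the metric is stable exactly when $b(q)=0$ for $0\leq q<3$. It is strictly stable exactly when $b(q)=0$ for $0\leq q\leq3$. This is the stated criterion.
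\end{proof}

To use the theorem we have to normalize weights. Suppose that a nowhere vanishing holomorphic $3$-form $u\Upsilon$ on $X$ has a definite charge. Then $u$ and $1/u$ restrict to CR functions of opposite charges, and both charges are nonnegative. So \emph{every such $3$-form has charge $3$.}

\begin{proposition}\label{prop:hypersurface}
Let $M$ be a Sasaki--Einstein link of $f$. A weighted homogeneous polynomial of degree $k$ has charge $3k/I$, and
\[
b(q)=\dim\Mil_{d-I+qI/3}\qquad\text{for }q>0 .
\]
Here $\Mil_k=0$ unless $k$ is a nonnegative integer.
\end{proposition}

\begin{proof}
The residue of $dz_0\wedge\dots\wedge dz_3/f$ is a nowhere vanishing holomorphic $3$-form of degree $I$ on $X$. It has charge $3$, which proves the first claim.

The hypersurface $Y=\{f=0\}$ is Stein and has depth three at its vertex. Thus $H^0(X,\mathcal{O})=\mathcal{O}(Y)$ and $H^1(X,\mathcal{O})=0$. The exact sequence
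\[
0\longrightarrow TX\longrightarrow\mathcal{O}^4\xrightarrow{\ df\ }\mathcal{O}\longrightarrow0
\]
on $X$ identifies $H^1(X,TX)$ with $\mathcal{O}(Y)/(\partial_0f,\dots,\partial_3f)$. This quotient is $\Mil$, because $f$ lies in its Jacobian ideal. Under the identification, $\Mil_k$ has degree $k-d$, and so it has charge $3(k-d)/I$. The formula now follows from Theorem~\ref{thm:criterion}.
\end{proof}

\begin{corollary}\label{cor:toric}
A compact simply connected toric Sasaki--Einstein five-manifold has coindex $3b_2(M)$ and nullity zero.
\end{corollary}

\begin{proof}
The cone $X$ is the complement of the vertex in a toric Gorenstein threefold with at most an isolated singularity \cite{BG}. This threefold has depth three, so $H^1(X,TX)$ is the space $T^1$ of first order deformations of the singularity \cite{Schlessinger}. By Altmann \cite{Altmann}, the torus acts on $T^1$ through a single character, the inverse of the character of the holomorphic volume form. Thus $H^1(X,TX)_w=0$ for $w\neq-3$, and $b(q)=0$ for $q\neq0$. Theorem~\ref{thm:spectrum} gives the result.
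\end{proof}

\section{Stability and its consequences}\label{sec:stability}

We quote two general results on a compact Einstein manifold with $\Ric=\kappa g$, $\kappa>0$. An element of $\ker\Delta_E$ is \emph{integrable} if it is tangent, modulo Lie derivatives of $g$, to a smooth curve of Einstein metrics. We write $\lambda_1$ for the first positive eigenvalue on functions.

\begin{enumerate}
\item[(A)] (Koiso \cite{Koiso2}; see \cite[12.30, 12.49]{Besse}.) The derivative at $g$ of a curve of Einstein metrics of constant volume is the sum of an element of $\ker\Delta_E$ and a Lie derivative of $g$. The premoduli space consists of the Einstein metrics of fixed volume near $g$ in a slice for the action of the diffeomorphism group. It is an analytic subset of a finite dimensional submanifold of the slice whose tangent space at $g$ is $\ker\Delta_E$.
\item[(B)] (Kr\"oncke \cite{Kr1,Kr2}, using the second variation formula of \cite{CHI,CaoHe}.) Assume that $g$ is stable, that $\lambda_1>2\kappa$, and that every element of $\ker\Delta_E$ is integrable. Then $g$ is a local maximum of the shrinker entropy and of the Yamabe functional, and $g$ is dynamically stable.
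\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:links}]
Put $k=\dim\Mil_d$. Since $I=1$, Proposition~\ref{prop:hypersurface} shows that $b(q)=0$ unless $q\in3\mathbb{Z}$, and that $b(3)=k$. By Theorem~\ref{thm:spectrum}, the coindex is $3b_2(M)$ and the nullity is $2k$. The charges of CR functions are also multiples of $3$, so Proposition~\ref{prop:scalar} gives
\begin{equation}\label{eq:gap}
\lambda_1\geq12>8=2\kappa .
\end{equation}

We now construct $2k$ real parameters of Einstein deformations. First we check that the orbifold $Z=X/\mathbb{C}^*$ has no nonzero holomorphic vector field. As $H^1(X,\mathcal{O})=0$, such a field lifts to a vector field of degree zero on $X$. This is the restriction of a polynomial vector field $W$ of degree zero on $\mathbb{C}^4$ with $W(f)\in\mathbb{C}f$. After subtracting a multiple of the Euler field, we have $W(f)=0$. The partial derivatives of $f$ form a regular sequence, so
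\[
W=\sum_{i<j}p_{ij}\big((\partial_if)\partial_j-(\partial_jf)\partial_i\big),\qquad \deg p_{ij}=w_i+w_j-d<0 .
\]
Hence $W=0$.

Choose polynomials $m_1,\dots,m_k$ of degree $d$ which represent a basis of $\Mil_d$, and let $f_t=f+\sum t_im_i$ for small $t\in\mathbb{C}^k$. The orbifolds $Z_t$ defined by $f_t$ form a smooth family, and the Sasaki--Einstein structure gives a K\"ahler--Einstein metric on $Z_0=Z$. By Matsushima's theorem, the kernel of the linearized Monge--Amp\`ere equation consists of potentials of holomorphic vector fields, so it is zero. The implicit function theorem yields K\"ahler--Einstein metrics on $Z_t$ which depend smoothly on $t$. They determine Sasaki--Einstein structures on the links of $f_t$ \cite{BG}. We regard these as a smooth family $g_t$ on $M$ with $g_0=g$, and we denote by $J_t$ the complex structures of the cones. The volume of $g_t$ is constant, since the Einstein constant is.

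By (A), differentiation at $t=0$ defines a real linear map $\mathbb{C}^k\to\ker\Delta_E$. We claim that it is injective. Suppose that the derivative $\dot g$ in a direction $v$ is a Lie derivative of $g$. After pulling back by diffeomorphisms of $M$, we may assume that $\dot g=0$. Then the metric and the connection of the cone are constant to first order. So $\dot J$ is parallel and skew, and it anticommutes with $J$. By means of $\Upsilon$ it corresponds to a parallel $1$-form $\alpha$ on $X$. The function $\alpha(e)$ is harmonic of degree one and has differential $\alpha$. If $\alpha\neq0$, then $5$ is an eigenvalue of $\Delta$ on $M$, which contradicts \eqref{eq:gap}. Hence $\dot J=0$, and the Kodaira--Spencer class in $H^1(X,TX)$ vanishes. Up to sign, this class is $\sum v_im_i\in\Mil_d$, so $v=0$.

Since $\dim\ker\Delta_E=2k$, the map is an isomorphism. Thus every element of $\ker\Delta_E$ is integrable. Moreover, when the family $g_t$ is moved into the slice, it fills a neighbourhood of $g$ in the submanifold of (A). This proves the second assertion. If $b_2(M)=0$, then $g$ is stable, and the last assertion follows from \eqref{eq:gap} and (B).
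\end{proof}

\section{Examples on the five-sphere}\label{sec:examples}

For integers $a_0,\dots,a_3\geq2$, consider the Brieskorn--Pham polynomial
\[
f=z_0^{a_0}+z_1^{a_1}+z_2^{a_2}+z_3^{a_3}.
\]
Its degree is $d=\operatorname{lcm}(a_0,\dots,a_3)$, its weights are $w_j=d/a_j$, and $I/d=\sum1/a_j-1$. The monomials $\prod z_j^{n_j}$ with $0\leq n_j\leq a_j-2$ form a basis of $\Mil$. In particular,
\begin{equation}\label{eq:count}
\dim\Mil_d=\#\Big\{(n_0,\dots,n_3):\ 0\leq n_j\leq a_j-2,\ \sum_j\frac{n_j}{a_j}=1\Big\}.
\end{equation}
We use three known facts.
\begin{enumerate}
\item[(C)] If two of the exponents are each coprime to the other three, the link is a homotopy sphere \cite{Brieskorn}. In dimension five it is therefore diffeomorphic to $\mathbb{S}^5$.
\item[(D)] Let $c_j=\gcd\big(a_j,\operatorname{lcm}(a_i:i\neq j)\big)$. By \cite[Theorem 34]{BGK}, there is a Sasaki--Einstein link of $f$ provided that
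\[
0<\sum_j\frac1{a_j}-1<\frac32\min_{i,j}\Big\{\frac1{a_i},\frac1{c_ic_j}\Big\}.
\]
\item[(E)] Its volume is $\pi^3dI^3/(27\,w_0w_1w_2w_3)$; see \cite{GMSY}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Consider the following eight polynomials.
\[
\begin{array}{l|r|l|c|r}
(a_0,a_1,a_2,a_3)& d\ \ & (w_0,w_1,w_2,w_3)&\dim\Mil_d&\pi^3/(27\operatorname{vol})\\ \hline
(2,3,7,41)&1722&(861,574,246,42)&0&2965284\\
(2,3,11,13)&858&(429,286,78,66)&0&736164\\
(2,3,8,23)&552&(276,184,69,24)&0&152352\\
(2,4,5,19)&380&(190,95,76,20)&0&72200\\
(2,4,7,9)&252&(126,63,36,28)&0&31752\\
(3,3,4,11)&132&(44,44,33,12)&0&5808\\
(3,3,5,7)&105&(35,35,21,15)&0&3675\\ \hline
(2,3,7,35)&210&(105,70,30,6)&5&6300
\end{array}
\]
In every row the weights add up to $d+1$, so $I=1$. At most one exponent equals $2$, so $w_i+w_j<d$ for $i\neq j$. Condition (C) holds in every row. So does (D), because $\sum1/a_j-1=1/d\leq1/105$, while $a_i\leq41$ and $c_ic_j\leq49$. We obtain Sasaki--Einstein metrics on $\mathbb{S}^5$ to which Theorem~\ref{thm:links} applies with $b_2=0$. The last column comes from (E). The volumes are pairwise different and smaller than the volume $\pi^3$ of the unit sphere, so none of the metrics is round.

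It remains to verify the fourth column. If $a_j$ is coprime to the other exponents, the equation in \eqref{eq:count} forces $n_j=0$. In the first two rows this disposes of all the $n_j$, and there is no solution. In the next five rows it leaves an equation $n/a+n'/a'=1$, where $(a,a')$ is $(2,8)$, $(2,4)$ or $(3,3)$. This has no solution with $n\leq a-2$ and $n'\leq a'-2$. In the last row we are left with $5n_2+n_3=35$, where $n_2\leq5$ and $n_3\leq33$. The solutions are given by $n_2=1,\dots,5$.

The first seven metrics thus have coindex and nullity zero, so they are strictly stable. They are isolated in their premoduli spaces. Hence the Einstein metric to which a nearby normalized Ricci flow converges is the given one, up to scaling and diffeomorphisms.

For the last metric, the premoduli space is a manifold of dimension ten. Its points are Sasaki--Einstein links of polynomials with the same weights and degree, and they have the same volume. Theorem~\ref{thm:links} applies to each of them, which completes the proof.
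\end{proof}

\begin{remark}
At the other extreme, take the exponents $(2,2,p,p+1)$ with $p\geq2$. The link is again $\mathbb{S}^5$, and there is a Sasaki--Einstein link of this polynomial by Collins and Sz\'ekelyhidi \cite{CS}. For $1\leq j\leq p-1$, the monomial $z_2^{j-1}z_3^{p-j}$ is nonzero in $\Mil$, and Proposition~\ref{prop:hypersurface} shows that it contributes to $b(q)$ for
\[
q=\frac{3j}{2p+1}\in\Big(0,\frac32\Big).
\]
By Theorem~\ref{thm:spectrum}, the coindex is at least $4(p-1)$. By Lemma~\ref{lem:primitive}, the number $9/(2p+1)^2$ is an eigenvalue of the Hodge Laplacian on $2$-forms. So among Einstein metrics on $\mathbb{S}^5$ with $\Ric=4g$, the coindex is unbounded and the first eigenvalue on $2$-forms has no positive lower bound.
\end{remark}

\begin{remark}
In higher dimensions, co-closed primitive $(1,1)$-forms need not be $\dbar$-harmonic, so Lemma~\ref{lem:primitive}(1) fails. A stability proof would then require eigenvalue bounds that cohomology does not provide. We do not know whether any sphere of dimension greater than five carries a stable Sasaki--Einstein metric that is not round.
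\end{remark}

\section{Appendix: computations over the cone}\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:formulas}]
The gradient of $r^k$ is $kr^{k-2}e$, and $\hDelta r^k=-k(k+4)r^{k-2}$. The Leibniz rule gives (1).

For a tensor $\tau$ of rate $\nu$, we have along $M$
\[
\hnabla^*\hnabla\tau=P\tau-\nu(\nu+4)\tau,
\]
where $P\geq0$ is the connection Laplacian of the restricted tensor bundle over $M$. If $-4<\Re\nu<0$, then $\nu(\nu+4)$ has negative real part and is not an eigenvalue of $P$. This proves (2).

From $\hnabla e=\mathrm{Id}$ we get $\hnabla^*\hnabla(e\lrcorner\tau)=e\lrcorner\hnabla^*\hnabla\tau+2\hdelta\tau$. The curvature tensor of $X$ annihilates $e$, so the curvature term in $\hDelta\tau$ has zero contraction with $e$. This gives (3).

For a $p$-form $\beta$ on $M$, the Hodge star of the cone gives $\hdelta(r^k\beta)=r^{k-2}\delta\beta$ and
\[
\hdelta(r^{k-1}dr\wedge\beta)=-(k+4-2p)r^{k-2}\beta-r^{k-3}dr\wedge\delta\beta .
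\]
Applying these to $d(r^k\beta)=kr^{k-1}dr\wedge\beta+r^kd\beta$, we obtain (4).

Finally, let $\tau=r^2h$, which has rate zero. For vector fields $Y,Z,W$ on $M$ we have, at $r=1$, the identities $\hnabla_YZ=\nabla_YZ-g(Y,Z)\partial_r$ and $\hnabla_Y\partial_r=Y$. Hence
\[
(\hnabla_Y\tau)(Z,W)=(\nabla_Yh)(Z,W),\qquad(\hnabla_Y\tau)(\partial_r,W)=-h(Y,W).
\]
Taking a trace gives the formula for the divergence; multiplication by a power of $r$ adds no term, since $e\lrcorner\tau=0$. Differentiating once more, we find that the components of $\hnabla^*\hnabla\tau$ involving $\partial_r$ are multiples of $\delta h$ and $\operatorname{tr}h$, while its tangential part is $\nabla^*\nabla h+2h$. By the Gauss equation, the curvature of $X$ acts on $\tau$ as $\mathring{R}h+h$ when $h$ is trace-free. So $\hDelta(r^2h)=\Delta_Eh$ for a TT-tensor $h$, and (5) follows from (1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dolbeault}]
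Let $\dbar_X$ be the Dolbeault operator of $X$. The group $H^k(X,\Lambda^jN)_q$ is computed by the complex $\mathcal{C}$ of $(j,\bullet)$-forms $\sigma$ on $X$ with $E\lrcorner\sigma=0$ and $\Lie_\xi\sigma=iq\sigma$. On this complex,
\[
\dbar_X(\overline E\lrcorner\sigma)+\overline E\lrcorner\dbar_X\sigma=\Lie_{\overline E}\sigma=\tfrac12(\Lie_e-q)\sigma .
\]
The subcomplex $\mathcal{C}_0$ defined by $\overline E\lrcorner\sigma=0$ and $\Lie_{\overline E}\sigma=0$ consists of the forms $r^q\beta$ with $\beta\in\Omega^{j,\bullet}(q)$. By \eqref{eq:d}, we have $\dbar_X(r^q\beta)=r^q\,\dbar\beta$.

Given $\sigma\in\mathcal{C}$, the equation $\Lie_{\overline E}\rho=\overline E\lrcorner\sigma$ is a linear ordinary differential equation along the rays of the cone. Let $\rho(\sigma)\in\mathcal{C}$ be the solution which vanishes at $r=1$. It satisfies $\overline E\lrcorner\rho(\sigma)=0$, so the form $\sigma'=\sigma-\dbar_X\rho(\sigma)$ has $\overline E\lrcorner\sigma'=0$ and $\dbar_X\sigma'=\dbar_X\sigma$. If $\dbar_X\sigma\in\mathcal{C}_0$, then $\Lie_{\overline E}\sigma'=\overline E\lrcorner\dbar_X\sigma=0$, so that $\sigma'\in\mathcal{C}_0$. Applied to closed forms, this shows that the inclusion $\mathcal{C}_0\subset\mathcal{C}$ is surjective in cohomology. Applied to primitives of elements of $\mathcal{C}_0$, it shows that the inclusion is injective in cohomology.
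\end{proof}

\end{document}
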